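\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\DC}{\mathrm{DC}}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cF}{\mathcal F}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\title[Modulus of continuity for multi-frequency cocycles]{Modulus of continuity of the Lyapunov exponent for analytic multi-frequency $M(m,\C)$ cocycles: an explicit exponent and the failure of H\"older continuity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Powell proved that a positive Lyapunov exponent of an analytic $2\times2$ cocycle on $\T^d$ is pointwise weak-H\"older continuous in cocycle and frequency at Diophantine frequencies. We prove a locally uniform estimate with the explicit modulus $\exp(-c|\ln h|^{1/\sigma})$, where $\sigma$ is the Diophantine exponent, for matrices of any size and rank with simple top exponent. We also prove joint continuity of all exponents at every rationally independent frequency. The weak-H\"older modulus cannot be replaced by a H\"older one: for every $d\ge2$ and every Diophantine frequency we construct an analytic Schr\"odinger operator with positive Lyapunov exponent whose integrated density of states is not H\"older continuous. For typical frequencies, the best weak-H\"older exponent for general cocycles lies between $1/d$ and $3/(d+1)$.
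\end{abstract}

\maketitle

\section{Introduction}

We study how the Lyapunov exponents of an analytic quasi-periodic cocycle vary with the cocycle and the frequency. Let $\T^d=\R^d/\Z^d$. For points we write $|x|$ for the maximum norm and $\|x\|$ for the distance to $\Z^d$. Matrices carry the operator norm. Fix $\rho>0$, and let $C_\rho$ be the space of bounded, holomorphic, $\Z^d$-periodic functions from $\{|\Im z|<\rho\}$ to $M(m,\C)$, with the supremum norm $\|\cdot\|_\rho$. For $A\in C_\rho$ and $\omega\in\T^d$ put
\[
A_n(x)=A(x+(n-1)\omega)\cdots A(x),\qquad
L_n(A,\omega)=\frac1n\int_{\T^d}\ln\|A_n(x)\|\,dx .
\]
The Lyapunov exponent $L=\lim L_n=\inf L_n\in[-\infty,\infty)$ is upper semicontinuous in $(A,\omega)$. Using the $k$th singular value in place of the norm gives the $k$th exponent $L^{(k)}$, and $L^{(1)}+\dots+L^{(k)}=L(\wedge^kA,\omega)$. The top exponent is \emph{simple} if
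\begin{equation}\label{gap}
L(\wedge^2A,\omega)<2L(A,\omega).
\end{equation}
For $m=1$ this means $A\not\equiv0$, and for $SL(2,\C)$ cocycles it means $L>0$. We call $\omega$ \emph{rationally independent} if $\|k\cdot\omega\|>0$ for all $k\in\Z^d\setminus\{0\}$. We write $\omega\in\DC(\tau,\sigma)$ if $\|k\cdot\omega\|\ge\tau|k|^{-\sigma}$ for all such $k$. This forces $\sigma\ge d$, and almost every $\omega$ admits every $\sigma>d$.

The basic example comes from the Schr\"odinger operator
\begin{equation}\label{op}
(H_x\psi)(n)=\psi(n+1)+\psi(n-1)+v(x+n\omega)\psi(n)
\end{equation}
with $v$ real analytic. Let $L(E)$ be the exponent of $\left(\begin{smallmatrix}E-v&-1\\1&0\end{smallmatrix}\right)$. The integrated density of states (IDS) is the distribution function of the measure $\nu(I)=\int\|\mathbf 1_I(H_x)\delta_0\|^2dx$. The Thouless formula $L(E)=\int\ln|E-E'|\,d\nu(E')$ gives, for real $E$,
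\begin{equation}\label{thouless}
L(E+i\eta)-L(E)\ge\tfrac{\ln 2}{2}\,\nu([E-\eta,E+\eta]).
\end{equation}

Goldstein and Schlag \cite{GS} showed that, where $L(E)>0$, both $L$ and the IDS are H\"older continuous if $d=1$ and $\omega$ is strongly Diophantine. You and Zhang \cite{YZ} covered all Diophantine $\omega\in\T$. For $d\ge2$, \cite{GS} gives only a \emph{weak-H\"older} modulus $\exp(-c|\ln h|^\gamma)$. To our knowledge it has remained open whether this loss is real; see the discussion in \cite[Section 2]{Sch}. At a fixed Diophantine frequency, weak-H\"older continuity was extended to larger matrices by Schlag \cite{Sch} and by Duarte and Klein \cite{DKbook,DK}, who allow $\det A\equiv0$. For the IDS, Liu \cite{Liu} obtained every $\gamma<1/(d^3\sigma^2)$, and every $\gamma<1/d^3$ for almost every $\omega$. He notes that \cite{GS} reaches $1/3$ when $d=2$.

Joint continuity in cocycle and frequency goes back to Bourgain and Jitomirskaya \cite{BJ}. It is known for $d=1$ and all $m$ by Avila, Jitomirskaya and Sadel \cite{AJS}, and for all $d$ when $m=2$ and $\det A\not\equiv0$ by Bourgain \cite{B} and Powell \cite{P1}. The work closest to ours is Powell's \cite[Theorem 1.1]{P2}. In the latter setting, and under \eqref{gap}, it gives a pointwise weak-H\"older modulus in $(A,\omega)$ at Diophantine $\omega$, with some $\gamma=\gamma(d,\sigma)$.

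Our first result strengthens that theorem.

\begin{theorem}\label{main}
Let $d,m\ge1$, $A\in C_\rho$ and $\omega\in\DC(\tau,\sigma)$, and assume \eqref{gap}. There are $C,c>0$ and a neighborhood $\cU$ of $(A,\omega)$ in $C_\rho\times\T^d$ such that
\[
|L(B,\alpha)-L(B',\alpha')|\le C\exp\big(-c|\ln h|^{1/\sigma}\big),\qquad h=\|B-B'\|_\rho+\|\alpha-\alpha'\|,
\]
whenever $(B,\alpha),(B',\alpha')\in\cU$ and $\alpha\in\DC(\tau,\sigma)$. No arithmetic condition is imposed on $\alpha'$.
\end{theorem}

\begin{remark}
The normalized exponent in \cite{P2} is $L(A,\omega)-\frac12L(\det A,\omega)$, and its positivity is \eqref{gap}. So the cases $m=1,2$ contain the main theorem of \cite{P2}, with $\gamma=1/\sigma$. Applied to $\wedge^kA$, the theorem covers $L^{(1)}+\dots+L^{(k)}$ whenever $L^{(k)}>L^{(k+1)}$.
\end{remark}

Without a gap or a Diophantine condition we still obtain continuity.

\begin{theorem}\label{joint}
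For all $d,m\ge1$, each $L^{(k)}:C_\rho\times\T^d\to[-\infty,\infty)$ is continuous at every $(A,\omega)$ with $\omega$ rationally independent.
\end{theorem}

The next two results limit any further improvement of Theorem \ref{main}. First, H\"older continuity is false as soon as $d\ge2$, even for Schr\"odinger operators.

\begin{theorem}\label{nonholder}
Let $d\ge2$, $\rho>0$ and $\omega\in\DC(\tau,\sigma)$. There is a real potential $v$, bounded and holomorphic on $\{|\Im z|<\rho\}$, such that $L(E)>0$ for all $E\in\R$ and, for every $a>0$,
\[
\limsup_{\eta\downarrow0}\frac{\nu([-\eta,\eta])}{\eta^a}=\infty,\qquad
\limsup_{\R\ni E\to0}\frac{|L(E)-L(0)|}{|E|^a}=\infty .
\]
\end{theorem}

Second, for general cocycles the exponent must decay like $1/d$.

\begin{theorem}\label{upper}
Let $d\ge3$. For almost every $\omega$ there is an entire periodic function $\phi$, nonnegative on $\T^d$ and with $\int\ln\phi>0$, with the following property. Put $A^h=\left(\begin{smallmatrix}\phi&h\\h&1\end{smallmatrix}\right)$, so that $A^0$ satisfies \eqref{gap}. For every $\gamma>3/(d+1)$ there are arbitrarily small $h>0$ with
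\[
L(A^h,\omega)-L(A^0,\omega)\ge\exp(-|\ln h|^\gamma).
\]
\end{theorem}

\begin{remark}
For almost every $\omega$ and $d\ge3$, the supremum of the exponents for which Theorem \ref{main} holds is thus in $[1/d,\,3/(d+1)]$. For $d=2$ it is in $[1/2,1]$, and the exponent $1$ fails. We do not determine its exact value.
\end{remark}

Theorem \ref{main}, \eqref{thouless} and compactness give the following for the IDS.

\begin{corollary}
Let $\omega\in\DC(\tau,\sigma)$ in \eqref{op}, and let $L>0$ on a compact set $I\subset\R$. Then $\nu([E-\eta,E+\eta])\le C\exp(-c|\ln\eta|^{1/\sigma})$ for $E\in I$ and $0<\eta<1$.
\end{corollary}

Section \ref{s2} collects the tools. Section \ref{s3} proves a rate of convergence valid for all frequencies, and Theorem \ref{joint}. The main point there is to follow the maximum of $\ln\|A_n\|$ rather than its mean. Section \ref{s4} treats finite scales, and Section \ref{s5} proves Theorem \ref{main}. Theorems \ref{upper} and \ref{nonholder} are proved in Sections \ref{s6} and \ref{s7}.

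\section{Preliminaries: upper bounds, Cartan's estimate, and return times}\label{s2}

The letters $C$ and $c$ denote large and small positive constants, which may change from line to line and never depend on the scale. When a cocycle $(B,\alpha)$ is understood, we write
\[
F(n)=\max_{x\in\T^d}\ln\|B_n(x)\|\ \ge\ nL_n(B,\alpha)\ \ge\ nL(B,\alpha).
\]
The first lemma is essentially due to Furman \cite{F}.

\begin{lemma}\label{furman}
Let $\|A\|_\rho<1$, let $\omega$ be rationally independent, and let $\lambda>L(A,\omega)$. Then $F(n)\le\lambda n+C$ for all $n$ and all $(B,\alpha)$ near $(A,\omega)$.
\end{lemma}

\begin{proof}
Choose $k$ and $T$ so that the continuous function $\varphi=\max(\ln\|A_k\|,-T)$ has mean less than $k\lambda$. Cutting $A_n$ into blocks of length $k$ with each of the $k$ offsets gives $k\ln\|A_n(x)\|\le\sum_{j=0}^{n-k}\varphi(x+j\omega)$. By unique ergodicity, $\max_x\|A_n(x)\|<e^{\lambda n}$ for some $n$. This condition is open, and submultiplicativity finishes the proof.
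\end{proof}

\begin{lemma}\label{cartan}
Suppose $\|B\|_\rho\le1$ and $F(n)=\ln\|B_n(x^*)\|\ge-\Lambda n$. For $0<r<\min(\rho,1)/6$ and $t>0$,
\[
\big|\{x:\|x-x^*\|\le r,\ \ln\|B_n(x)\|<F(n)-tnr\}\big|\le Ce^{-ct}r^d,
\]
where $C,c$ depend only on $d,\rho,\Lambda$.
\end{lemma}

\begin{proof}
Cartan's estimate \cite[Ch.~I, Theorem 11]{Lev} implies the following. If $f$ is holomorphic on $|\zeta|\le6$, $f(0)=1$ and $\ln|f|\le S$, then $|\{\zeta\in[-1,1]:\ln|f(\zeta)|<-tS\}|\le Ce^{-t}$.

The three lines theorem gives $\ln\|B_n(z)\|\le(1-|\Im z|/\rho)F(n)\le F(n)+\Lambda n|\Im z|/\rho$. Take unit vectors $v,w$ with $\langle B_n(x^*)v,w\rangle=e^{F(n)}$. For $y\in\R^d$ with $|y|=1$, apply Cartan's estimate to $f(\zeta)=e^{-F(n)}\langle B_n(x^*+r\zeta y)v,w\rangle$ with $S=6\Lambda nr/\rho$. Then integrate in polar coordinates.
\end{proof}

We use the Avalanche Principle of \cite{GS} only in the following three-matrix form, which needs no invertibility.

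\begin{lemma}\label{ap}
For all $X,Y,Z\in M(m,\C)$,
\[
\big|\,\|ZYX\|\,\|Y\|-\|ZY\|\,\|YX\|\,\big|\le\|Z\|\,\|{\wedge^2Y}\|\,\|X\|.
\]
\end{lemma}

\begin{proof}
Let $v,v',w,w'$ be unit vectors. Then
\[
\langle ZYXv,w\rangle\langle Yv',w'\rangle-\langle ZYv',w\rangle\langle YXv,w'\rangle
=\langle(\wedge^2Y)(Xv\wedge v'),\,Z^*w\wedge w'\rangle .
\]
The suprema of the moduli of the two products on the left are $\|ZYX\|\|Y\|$ and $\|ZY\|\|YX\|$.
\end{proof}

The frequency enters through the covering radius $R_t(\alpha)=\max_x\min_{0\le j\le t}\|x-j\alpha\|$. It is nonincreasing in $t$, tends to $0$ if $\alpha$ is rationally independent, and satisfies
\begin{equation}\label{Rlip}
|R_t(\alpha)-R_t(\alpha')|\le t\|\alpha-\alpha'\|.
\end{equation}
Khintchine's transference theorem \cite[Ch.~V, Theorem XVII]{Cas} provides $C_d$ such that, for $t>2$, we have $R_t(\alpha)\le r$ whenever $\max(t\|k\cdot\alpha\|,r|k|)\ge C_d$ for all $k\ne0$. Hence
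\begin{equation}\label{cover}
R_t(\alpha)\le C(d,\tau,\sigma)\,t^{-1/\sigma}\qquad(t\ge1,\ \alpha\in\DC(\tau,\sigma)).
\end{equation}

As in \cite{BJ,B}, arbitrary frequencies are handled through times at which the orbit nearly returns. Put $r_n=\min\{\|q\alpha\|:n/4\le q\le n/2\}$.

\begin{lemma}\label{returns}
Let $\alpha\in\T^d$ be arbitrary. If a finite or infinite sequence satisfies $n_0\ge16$ and $n_{s+1}\ge\frac98n_s$, then $\sum_sr_{n_s}\le C(d)R_{n_0/8}(\alpha)^{1/2}$.
\end{lemma}

\begin{proof}
Taking $q=\lceil n/4\rceil+j$ with $0\le j\le n/8$ shows that $r_n\le R_{n/8}(\alpha)$ for $n\ge16$. Fix $\eta\le1/2$, and let $E_t$ be the union of the balls of radius $\eta/2$ about the points $j\alpha$, $0\le j\le t$. Then $\eta^d\le|E_t|\le1$.

Suppose $r_n>\eta$, and choose an integer $p\in[5n/16,7n/16]$. The sets $E_{n/16}$ and $E_{n/16}+p\alpha$ are disjoint subsets of $E_n$, so $|E_n|\ge2|E_{n/16}|$. Since $n_{s+24}\ge16n_s$, at most $24d\log_2(1/\eta)$ indices $s$ have $r_{n_s}>\eta$. Integrate this bound over $0<\eta<R_{n_0/8}(\alpha)$.
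\end{proof}

\section{Lyapunov exponents: local uniform rate of convergence for arbitrary frequencies}\label{s3}

In Sections \ref{s3}--\ref{s5} we fix $(A,\omega)$ satisfying \eqref{gap}, with $\omega$ rationally independent. After multiplying by a constant, $\|A\|_\rho<1$. Put $L_*=L(A,\omega)$ and $\Lambda=|L_*|+1$. Fix $g\in(0,1)$ with $L(\wedge^2A,\omega)<2L_*-g$, and let $0<\kappa\le g/100$. By Lemma \ref{furman} there is an open neighborhood $\cU$ of $(A,\omega)$ on which
\[
\|B\|_\rho<1,\qquad\|B_n(x)\|\le Ce^{(L_*+\kappa)n},\qquad\|{\wedge^2B_n(x)}\|\le Ce^{(2L_*-g)n}\qquad(x\in\T^d).
\]
All constants and thresholds below are uniform on $\cU$. Call $x$ \emph{$n$-good} if $\|B_n(x)\|\ge e^{(L_*-3\kappa)n}$.

\begin{lemma}\label{local}
If $n$ is large, $1\le q\le n/2$, and both $x$ and $x+q\alpha$ are $n$-good, then
\[
\big|\ln\|B_{n+q}(x)\|+\ln\|B_{n-q}(x+q\alpha)\|-\ln\|B_n(x)\|-\ln\|B_n(x+q\alpha)\|\big|\le e^{-gn/4}.
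\]
\end{lemma}

\begin{proof}
Apply Lemma \ref{ap} to $X=B_q(x)$, $Y=B_{n-q}(x+q\alpha)$ and $Z=B_q(x+n\alpha)$, and divide by $\|ZY\|\|YX\|$. The right side becomes at most $Ce^{2\kappa q+6\kappa n-g(n-q)}\le Ce^{(7\kappa-g/2)n}$.
\end{proof}

It follows that $F$ is almost convex at return times.

\begin{lemma}\label{convex}
There is $C_1$ with the following property. Suppose $r=r_n+1/n$ is sufficiently small and $F(n)\ge(L_*-2\kappa)n$. If $q\in[n/4,n/2]$ realizes $r_n$, then
\[
F(n+q)+F(n-q)\ge2F(n)-C_1nr .
\]
\end{lemma}

\begin{proof}
Apply Lemma \ref{cartan} with radius $2r$, taking for $t$ a constant so large that the exceptional set has measure less than $r^d/2$. Then some $x$ with $\|x-x^*\|\le r$ is such that $\ln\|B_n\|\ge F(n)-2tnr$ at both $x$ and $x+q\alpha$. For small $r$ both points are $n$-good. Now use Lemma \ref{local} and $nr\ge1$.
\end{proof}

\begin{theorem}\label{rate}
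After shrinking $\cU$, all $(B,\alpha)\in\cU$ and all large $N$ satisfy $L(B,\alpha)\ge L_*-\kappa$ and
\[
0\le L_N(B,\alpha)-L(B,\alpha)\le\Delta_N(\alpha):=C\big(N^{-1/2}+R_{\sqrt N/(8\Lambda)}(\alpha)^{1/2}\big).
\]
\end{theorem}

\begin{proof}
We claim that, for a suitable $C$ and a small constant $\delta\in(0,\kappa/2)$,
\begin{equation}\label{claim}
\Delta_N(\alpha)<\delta\ \text{ and }\ \frac{F(N)}N>L_*-\frac{3\kappa}2\quad\Longrightarrow\quad L(B,\alpha)\ge\frac{F(N)}N-\Delta_N(\alpha).
\end{equation}
The quantities $F(N)$ and $\Delta_N$ are continuous in $\alpha$, and $L$ is upper semicontinuous. So we may assume that $\alpha$ is rationally independent. Then $F(n)/n\to L:=L(B,\alpha)$ by Lemma \ref{furman}.

Put $\lambda_0=F(N)/N-N^{-1/2}$. As long as $\lambda_s>L$, the function $G_s(n)=F(n)-\lambda_sn$ tends to $-\infty$. Let $n_s$ be its largest maximizer, and set
\[
\lambda_{s+1}=\lambda_s-8C_1(r_{n_s}+1/n_s).
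\]
We have $G_s(n_s)\ge G_s(N)\ge\sqrt N$. Thus $F(n_s)>\lambda_sn_s$, and $n_0\ge\sqrt N/\Lambda$ because $F\le0$.

We show by induction that $n_{s+1}\ge\frac98n_s$ whenever $n_{s+1}$ is defined. If $n_0,\dots,n_s$ grow at this rate, Lemma \ref{returns} gives
\begin{equation}\label{slopes}
\lambda_s>\lambda_{s+1}\ge F(N)/N-\Delta_N(\alpha)>L_*-2\kappa .
\end{equation}
This fixes $C$. If $\delta$ is small, Lemma \ref{convex} applies at $n=n_s$. Since $G_s(n-q)\le G_s(n)$, it yields $G_s(n+q)\ge\max G_s-C_1nr$. For $j\le9n/8$ we have $n+q-j\ge n/8$, so
\[
G_{s+1}(n+q)-G_{s+1}(j)\ge-C_1nr+8C_1r(n+q-j)\ge0 .
\]
Hence $n_{s+1}>9n/8$, which completes the induction.

If the procedure stops, then $L\ge\lambda_s$ for some $s$. Otherwise $L=\lim F(n_s)/n_s\ge\lim\lambda_s$. In both cases \eqref{slopes} and the choice of $\lambda_0$ prove \eqref{claim}.

Now fix $N_0$ with $\Delta_{N_0}(\omega)<\delta$. At $(A,\omega)$ we have $F(N_0)\ge L_*N_0$. Shrink $\cU$ so that $\Delta_{N_0}(\alpha)<\delta$ and $F(N_0)>(L_*-\kappa/2)N_0$ on it. By \eqref{claim}, $L\ge L_*-\kappa$ on $\cU$. Consequently $F(N)/N\ge L_N\ge L_*-\kappa$ for every $N$, and \eqref{claim} applies to all $N\ge N_0$.
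\end{proof}

\begin{proof}[Proof of Theorem \ref{joint}]
Since $\kappa$ can be arbitrarily small, Theorem \ref{rate} and upper semicontinuity show that $L$ is continuous at $(A,\omega)$ under \eqref{gap}. Upper semicontinuity alone suffices if $L(A,\omega)=-\infty$. In the remaining case let $k$ be the multiplicity of the top exponent. Then $\wedge^kA$ satisfies \eqref{gap}, so $L(B,\alpha)\ge\frac1kL(\wedge^kB,\alpha)\to L(A,\omega)$. Thus $L$ is continuous at $(A,\omega)$ in all cases.

Apply this to the exterior powers. If $L(\wedge^kA,\omega)$ is finite, $L^{(k)}$ is a difference of two functions that are finite and continuous at $(A,\omega)$. Otherwise $L^{(k)}(B,\alpha)\le\frac1kL(\wedge^kB,\alpha)\to-\infty=L^{(k)}(A,\omega)$.
\end{proof}

\section{Large deviations and finite-scale continuity}\label{s4}

Fix a constant $C_*$. We say that $\alpha$ is \emph{Diophantine up to time $T$} if $R_t(\alpha)\le C_*t^{-1/\sigma}$ for $1\le t\le T$. Constants may now depend on $C_*$ and $\sigma$.

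The next proof applies Cartan's estimate on one small ball, which every orbit visits. Working on a small ball with controlled growth is similar in spirit to Kovrijkine's proof of the Logvinenko--Sereda theorem \cite{K}.

\begin{theorem}\label{ldt}
Let $(B,\alpha)\in\cU$, let $n$ be large, and let $\alpha$ be Diophantine up to time $n$. The set of points that are not $n$-good has measure at most $e^{-cn^{1/\sigma}}$. Moreover, $\ln\|B_n\|$ has $L^2$ norm at most $Cn$.
\end{theorem}

\begin{proof}
Let $T=\lfloor\kappa n/\Lambda\rfloor$ and $r=C_*T^{-1/\sigma}$. By Theorem \ref{rate}, $F(n+T)\ge(L_*-\kappa)(n+T)\ge(L_*-2\kappa)n$. Let $x^*$ maximize $\|B_{n+T}\|$.

For each $x$ there is $0\le j\le T$ with $\|x-j\alpha-x^*\|\le r$. Since $\|B\|_\rho<1$, we have $\|B_n(x)\|\ge\|B_{n+T}(x-j\alpha)\|$. Lemma \ref{cartan} at scale $n+T$, summed over $j$, therefore gives
\[
|\{x:\ln\|B_n(x)\|<(L_*-2\kappa-t)n\}|\le Cn\exp(-ctn^{1/\sigma})\qquad(t>0).
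\]
Take $t=\kappa$ for the first assertion. For the second, integrate over $t\ge\kappa$ and use $\ln\|B_n\|\le0$.
\end{proof}

\begin{corollary}\label{finite}
Let $(B,\alpha),(B',\alpha')\in\cU$ be at distance $h$, with both frequencies Diophantine up to a large time $n$. Then
\[
|L_n(B,\alpha)-L_n(B',\alpha')|\le Cne^{\Lambda n}h+Ce^{-cn^{1/\sigma}}.
\]
\end{corollary}

\begin{proof}
By telescoping and Cauchy's estimate, the two $n$-step products differ by at most $Cn^2h$ on $\T^d$. At points that are $n$-good for both cocycles, both norms exceed $e^{-\Lambda n}$, so their logarithms differ by at most $Cn^2e^{\Lambda n}h$. On the remaining set use Theorem \ref{ldt} and the Cauchy--Schwarz inequality.
\end{proof}

\section{Weak-H\"older continuity in cocycle and frequency}\label{s5}

Following \cite{GS}, we approximate $L$ by $\widetilde L_n=2L_{2n}-L_n$.

\begin{lemma}\label{double}
If $(B,\alpha)\in\cU$, $n$ is large, and $\alpha$ is Diophantine up to time $4n$, then $|\widetilde L_{2n}-\widetilde L_n|\le Ce^{-cn^{1/\sigma}}$.
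\end{lemma}

\begin{proof}
Integrate Lemma \ref{local} with $(2n,n)$ and with $(3n,n)$ in place of $(n,q)$. Where the lemma does not apply, use Theorem \ref{ldt} and the Cauchy--Schwarz inequality. This shows that
\[
e_1=3L_{3n}+L_n-4L_{2n}\qquad\text{and}\qquad e_2=4L_{4n}+2L_{2n}-6L_{3n}
\]
are $O(e^{-cn^{1/\sigma}})$. Finally, $\widetilde L_{2n}-\widetilde L_n=e_1+e_2/2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Shrinking $\cU$, we may assume that $h>0$ is small. For $1\le t\le h^{-1/2}$ we have $th\le t^{-1/\sigma}$. By \eqref{Rlip} and \eqref{cover}, both $\alpha$ and $\alpha'$ are therefore Diophantine up to time $h^{-1/2}$, with $C_*=C_*(d,\tau,\sigma)$.

Let $n=\lfloor|\ln h|/(4\Lambda)\rfloor$, and choose $N=2^sn$ with $\frac14h^{-1/2}<N\le\frac12h^{-1/2}$. For either cocycle, Lemma \ref{double} summed over the scales $n,2n,\dots,N/2$ and Theorem \ref{rate} give
\[
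|\widetilde L_n-L|\le|\widetilde L_n-\widetilde L_N|+|\widetilde L_N-L|\le Ce^{-cn^{1/\sigma}}+CN^{-1/(4\sigma)}.
\]
By Corollary \ref{finite}, the two values of $\widetilde L_n$ differ by at most $Cnh^{1/2}+Ce^{-cn^{1/\sigma}}$. Since $\sigma\ge1$, each of these errors is at most $C\exp(-c|\ln h|^{1/\sigma})$.
\end{proof}

\section{An upper bound for the weak-H\"older exponent}\label{s6}

We shall make $\phi$ nearly vanish at many points of one orbit segment. Counts of orbit points near algebraic sets are studied in \cite{LPTWZZ}. We need a compact hypersurface, and we find one by the classical pigeonhole argument for lattice points on spheres.

Let $\omega\in\R^d$ be rationally independent, with $\|j\omega\|\ge c_\epsilon|j|^{-1/d-\epsilon}$ for all $j\ne0$ and every $\epsilon>0$. This holds almost everywhere. Let $\mathcal Q$ be the open set of real quadratic forms with $Q(x)>9|x|^2$ for $x\neq0$.

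\begin{lemma}\label{ellipsoid}
Let $3/(d+1)<\beta<1$. Every nonempty open subset of $\mathcal Q$ contains, for arbitrarily large $N$, a form $Q$ such that $j\omega\in\{Q=1\}+\Z^d$ for at least $N^{1-\beta}$ integers $|j|\le N$.
\end{lemma}

\begin{proof}
By Dirichlet's theorem there are primitive vectors $(k_0,k)\in\Z\times\Z^d$, with $|k|\to\infty$, such that $|k_0+k\cdot\omega|=R^{-d}$ and $R\ge|k|$. Put
\[
\Gamma=\{j\omega+p:\ j\in\Z,\ p\in\Z^d,\ k\cdot p=jk_0\}\subset\R^d .
\]
The map $(j,p)\mapsto(jk_0-k\cdot p,\,j\omega+p)$ has determinant $\pm R^{-d}$, and its first coordinate maps $\Z^{d+1}$ onto $\Z$. So $\Gamma$ is a lattice of covolume $R^{-d}$.

For $x=j\omega+p\in\Gamma$ we have $|k\cdot x|=|j|R^{-d}$, so $|j|\le dR^{d+1}|x|$. Together with $|x|\ge\|j\omega\|$, this gives $|x|\ge R^{-1-o(1)}$ for $x\ne0$. By Minkowski's second theorem, $\Gamma$ has a basis of vectors of length $R^{-1+o(1)}$. By Cramer's rule, the dual linear forms $\xi_1,\dots,\xi_d$ have norm at most $R^{1+o(1)}$.

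Take $Q_0$ in the given open set, and fix small $\epsilon,\eta>0$. Write $Q_0=\sum_{i\le l}q_{il}\xi_i\xi_l$, and round each $q_{il}$ to a multiple of $R^{-2-\epsilon}$. The resulting form $Q_1$ tends to $Q_0$, and $Q_1(\Gamma)\subset R^{-2-\epsilon}\Z$. The shell $\{1\le Q_1\le1+\eta\}$ contains at least $c_\eta R^d$ points of $\Gamma$, because $\Gamma$ has a fundamental cell of diameter $o(1)$. So some level set $\{Q_1=u\}$ in this shell contains at least $cR^{d-2-\epsilon}$ of them. These points have $|x|<1/2$, hence distinct values of $j$. Take $Q=Q_1/u$ and $N=\lceil dR^{d+1}\rceil$, and note that $1-\beta<(d-2)/(d+1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{upper}]
The function $f_Q(z)=\prod_{p\in\Z^d}(1-e^{1-Q(z-p)})$ is entire, periodic, real on $\R^d$ and not identically zero. It depends continuously on $Q$ and vanishes on $\{Q=1\}+\Z^d$. By Lemma \ref{ellipsoid} and Baire's theorem, some $Q\in\mathcal Q$ has the following property. For each rational $\beta\in(3/(d+1),1)$ there are infinitely many $N$ such that $|f_Q(j\omega)|<e^{-N}$ for at least $N^{1-\beta}$ integers $|j|\le N$. Let $\phi=\lambda f_Q^2$, with $\lambda$ so large that $\int\ln\phi>0$. Then $L(A^0,\omega)=\int\ln\phi$.

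Fix such a $\beta<\gamma$ and a large such $N$. Put $n=2N+1$ and $h=e^{-N}$. Let $E$ be the ball of radius $r=\exp(-C_2N^\beta)$ about $-N\omega$. If the constant $C_2$ is large, then
\[
\prod_{j=0}^{n-1}\phi(x+j\omega)\le C^nr^{N^{1-\beta}}=C^ne^{-C_2N}\le h^3\qquad(x\in E).
\]
Successive visits of an orbit to $E$ are more than $n$ steps apart, since $\|j\omega\|>2r$ for $1\le j\le n$.

We now switch between the two coordinate directions, a mechanism familiar from random cocycles \cite{BV,DKS}. The $(1,1)$ entry of a long product of the matrices $A^h$ is a sum of nonnegative weights of paths in $\{1,2\}$. Consider the path that stays at $1$, except that at each visit to $E$ it moves to $2$ and returns on the $n$th step. (Ignore a visit too close to the end.) Each excursion replaces a factor of at most $h^3$ by $h^2$. By the ergodic theorem,
\[
L(A^h,\omega)-\int\ln\phi\ \ge\ |E|\,|\ln h|\ \ge\ \exp(-dC_2N^\beta)\ \ge\ \exp(-|\ln h|^\gamma).\qedhere
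\]
\end{proof}

\section{Failure of H\"older continuity for Schr\"odinger operators}\label{s7}

We construct an eigenvalue that is flat to higher and higher order in the phase. Ye and You \cite{YY} used a zero of fixed finite order to obtain arbitrarily small positive H\"older exponents when $d=1$. Here the order increases without bound, because Taylor coefficients are cancelled one after another by resonances with distant sites. Unwanted resonances are removed by varying the potential, an idea used in another form by Chan \cite{Ch}.

Throughout, $d\ge2$ and $\omega\in\DC(\tau,\sigma)$. Thus $\sigma\ge2$ and $\|j\omega\|\ge\tau|j|^{-\sigma}$ for $j\neq0$. Put
\[
b=\frac1{2\sigma},\qquad\theta=1-b>b,\qquad\varrho(x)=\sum_{i=1}^d\sin^2\pi x_i\asymp\|x\|^2 .
\]
In this section $h$ is an increment of the phase, and $j^k$ is the Taylor polynomial of degree $k$ at $h=0$. We measure polynomials by their largest coefficient.

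\subsection{Setting}
Finitely many points $z_i\in\T^d$ are \emph{separated}, with constant $\eta>0$, if $\|z_i-z_l+j\omega\|\ge\eta(1+|j|)^{-\sigma}$ for $i\ne l$ and $j\in\Z$. Almost every tuple is separated. Fix separated points $z_0,\dots,z_{2d}$. Choose a real trigonometric polynomial $V_*$ that vanishes at all of them and has the linear parts $\pm h_1,\dots,\pm h_d$ at $z_1,\dots,z_{2d}$. Adding a typical multiple of $\prod_i\varrho(x-z_i)$ and using the Borel--Cantelli lemma, we may assume
\begin{equation}\label{start}
|V_*(z_i+j\omega)|\ge c|j|^{-C}\qquad(j\ne0).
\end{equation}

We work with $\varepsilon$ times the operator \eqref{op}, which has hopping $\varepsilon$ and potential $V=\varepsilon v$. Let $\nu_V$ be its density of states measure, and let $S^V=\left(\begin{smallmatrix}V&-\varepsilon\\\varepsilon&0\end{smallmatrix}\right)$. Theorem \ref{ldt} applies near a multiple of the singular cocycle $\operatorname{diag}(V_*,0)$. It gives $\Lambda_0,\varepsilon_0>0$ and an open $\|\cdot\|_\rho$-ball $\cV$ of real potentials about $V_*$ such that
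\begin{equation}\label{sldt}
|\{x:\|S^V_n(x)\|<e^{-\Lambda_0n}\}|\le e^{-cn^{2b}}\qquad(V\in\cV,\ 0\le\varepsilon\le\varepsilon_0,\ n\text{ large}).
\end{equation}
We take $\varepsilon_0\le e^{-\Lambda_0-2}$. Since $\int\ln|E-V_*|>-\infty$ for all $E$, Theorem \ref{joint} and compactness bound $L(S^{E-V},\omega)$ from below, uniformly for $E$ in an interval containing all the spectra, once $\cV$ and $\varepsilon_0$ are small. The transfer matrix is $\varepsilon^{-1}S^{E-V}$, and its exponent is always positive off the spectrum. So, after decreasing $\varepsilon_0$, \emph{the Lyapunov exponent is positive at all energies for $V\in\cV$ and $0<\varepsilon\le\varepsilon_0$.} The constants and thresholds in Lemmas \ref{decay}, \ref{step} and \ref{complete} are uniform in $V\in\cV$, in $\varepsilon\in[0,\varepsilon_0]$ and in the points involved.

For a finite set $I\subset\T^d$, let $H_I(h)$ be the matrix on $\ell^2(I)$ with diagonal entries $V(x+h)$ and with entries $\varepsilon$ between $x$ and $x\pm\omega$. Put
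\[
G_I(h)=H_I(h)^{-1},\qquad t_I(h)=\varepsilon^{\#I+1}/\det H_I(h).
\]
The notation $\|G_I\|$ refers to $h=0$. If $I$ is an orbit segment, $t_I$ is $\pm\varepsilon^2$ times the entry of $G_I$ joining its endpoints. A Neumann series gives the following fact.
\begin{itemize}
\item[(P)] If $\|G_I\|\le X$ and $\#I\le X$, then complex changes of size at most $X^{-2}/4$ in the diagonal entries change $\|G_I\|$ and $|\det H_I|$ by at most a factor $2$.
\end{itemize}
In particular, $G_I$ and $t_I$ are holomorphic on $|h|\le cX^{-2}$. By Cauchy's estimates, the $k$-jet of a function holomorphic there is at most $C_kX^{2k}$ times its supremum.

The next lemma is a version of the spectral form of the large deviation theorem in \cite{GSV}.

\begin{lemma}\label{decay}
If $I$ is an orbit segment of large length $n$ and $\|G_I\|\le e^{2n^b}$, then $|t_I(0)|\le e^{-n}$.
\end{lemma}

\begin{proof}
By \eqref{sldt} there is a real $h$ with $|h|\le e^{-cn^{2b}}$ such that the product of $S^V$ along $I+h$ has norm at least $e^{-\Lambda_0n}$. Up to signs and powers of $\varepsilon$, the entries of this product are the determinants of $H_I(h)$ with none, one or both endpoints removed. By Jacobi's identity, each is $\det H_I(h)$ times a minor of $G_I(h)$ of order at most $2$. By (P), $|\det H_I(0)|\ge ce^{-\Lambda_0n-4n^b}$. Now use $\varepsilon\le e^{-\Lambda_0-2}$.
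\end{proof}

The \emph{arms} at a point $z$ are the segments $I_N^\pm(z)=\{z\pm j\omega:1\le j\le N\}$. Eliminating two arms leaves the Schur complement
\[
\Phi^z_{N',N}(h)=V(z+h)-\varepsilon^2G_{I^-_{N'}(z)}(h)_{z-\omega,z-\omega}-\varepsilon^2G_{I^+_N(z)}(h)_{z+\omega,z+\omega}.
\]
We write $\Phi^z_N=\Phi^z_{N,N}$, and append $[V]$ when the potential needs to be specified. For $M<N$ and $y=z\pm(M+1)\omega$, block inversion gives
\begin{equation}\label{res}
\varepsilon^2\big[(G_{I_N^\pm(z)})_{z\pm\omega,z\pm\omega}-(G_{I_M^\pm(z)})_{z\pm\omega,z\pm\omega}\big]=t_{I_M^\pm(z)}^2\,(G_{I_N^\pm(z)})_{y,y}.
\end{equation}
Call $z$ \emph{regular} if $\|G_{I_N^\pm(z)}\|\le e^{N^b}$ for all large $N$. In that case \eqref{res}, (P) and Lemma \ref{decay} give $|j^k(\Phi^z_{N+1}-\Phi^z_N)|\le e^{-2N+C_kN^b}$. So there is a formal power series $\Phi^z$ such that, for each $k$,
\begin{equation}\label{limit}
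|j^k\Phi^z_N-j^k\Phi^z|\le e^{-N}\qquad(N\text{ large}).
\end{equation}

\begin{lemma}\label{flat}
If $z$ is regular, $k\ge1$ and $j^k\Phi^z=0$, then $\nu_V([-\eta,\eta])\ge\eta^{2d/k}$ for $\eta=e^{-N/2}$ and all large $N$.
\end{lemma}

\begin{proof}
Let $h$ be real with $|h|\le e^{-N/(k+1)}$, and let $H$ be the operator on $\ell^2(\Z)$ with phase $z+h$. By \eqref{limit}, (P) and Taylor's formula, $|\Phi_N^z(h)|\le e^{-N+CN^b}$. Let $\psi$ be supported in $[-N,N]$, with $\psi(0)=1$ and $(H\psi)(j)=0$ for $1\le|j|\le N$. Then $\|\psi\|\le Ce^{N^b}$ and $(H\psi)(0)=\Phi^z_N(h)$. The entries of $H\psi$ at $\pm(N+1)$ have modulus $|t_{I_N^\pm(z)}(h)|\le2e^{-N}$.

With $P=\mathbf 1_{[-\eta,\eta]}(H)$ we get $\|\psi-P\psi\|\le\|H\psi\|/\eta\le1/2$. Hence $|\langle P\delta_0,\psi\rangle|\ge1/2$ and $\|P\delta_0\|\ge ce^{-N^b}$. Integrating over $h$ gives $\nu_V([-\eta,\eta])\ge ce^{-dN/(k+1)-2N^b}\ge e^{-dN/k}$.
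\end{proof}

\subsection{Interpolation along an orbit}
Because $d\ge2$, values on an orbit segment can be prescribed at subexponential cost.

\begin{lemma}\label{interp}
Let $M$ be large, $x,z\in\T^d$, and $O=\{z+j\omega:|j|\le M\}$. There is a real trigonometric polynomial $P$ with $P(x)=1$, $P=0$ on $O\setminus\{x\}$, and
\[
\|P\|_\rho\le e^{M^\theta}\operatorname{dist}(x,O\setminus\{x\})^{-2}.
\]
\end{lemma}

\begin{proof}
Take $r=CM^{-1/\sigma}\ge R_M(\omega)$. Among the points $j\omega$, $0\le j\le M$, there are $cr^{-d}$ with mutual distances at least $3r$. The translates of a ball of radius $r$ by these points are disjoint. Each contains at least as many points of $\{z+j\omega:|j|\le2M\}$ as the original ball contains of $O$. So every ball of radius $r$ contains at most $CMr^d$ points of $O$.

Let $w$ be a point of $O$ nearest to $x$, and let $Y=(O\setminus\{w\})\cup\{x\}$. Distinct points of $Y$ are at least $cM^{-\sigma}$ apart. Since $Mr^d\ge1$, balls of radius $r$ still contain at most $CMr^d$ of them. With $l=\lceil1/r\rceil$, put
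\[
\chi(u)=\prod_{i=1}^d\Big(\frac{\sin\pi lu_i}{l\sin\pi u_i}\Big)^2,\qquad
Q_y(u)=\chi(u-y)^n\prod_{\substack{y'\in Y\\0<\|y'-y\|<r}}\frac{\varrho(u-y')}{\varrho(y-y')}\qquad(y\in Y).
\]
We have $\chi(0)=1$, $\|\chi\|_\rho\le e^{C/r}$, and $0\le\chi(u)\le1/4$ for real $u$ with $\|u\|\ge r$. The last product has norm at most $\exp(CMr^d\ln M)$. Take $n=\lceil C'Mr^d\ln M\rceil$ with $C'$ large. Then $Q_y(y)=1$, $|Q_y|\le M^{-2}$ on $Y\setminus\{y\}$, and
\[
\ln\|Q_y\|_\rho\le CMr^{d-1}\ln M\le CM^{1-2b}\ln M=o(M^\theta).
\]
The matrix $(Q_y(y'))$ is within $1/2$ of the identity. So a linear combination of the $Q_y$, with coefficients at most $2$, equals $1$ at $x$ and vanishes on $Y\setminus\{x\}$. If $x\ne w$, multiply it by $\varrho(u-w)/\varrho(x-w)$.
\end{proof}

\subsection{Removing resonances while prescribing jets}
At scale $M$ we write $K=e^{M^\theta}$. Given points $y_1,\dots,y_p$, called \emph{centers}, let $\cF=\{y_i+j\omega:1\le i\le p,\ |j|\le M\}$. Given also $V$ and a constant $C_0$, consider the following conditions.
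\begin{enumerate}
\item[(i)] The ball of radius $3/K$ about $V$ lies in $\cV$.
\item[(ii)] $\|G_{I_M^\pm(y_i)}\|\le e^{2M^b}$ for all $i$.
\item[(iii)] The $p(2M+1)$ points of $\cF$ have mutual distances at least $K^{-C_0}$.
\end{enumerate}
An arm $I=I_N^\pm(y_i)$ with $M\le N\le K^{C_0}$ is \emph{admissible} if $\operatorname{dist}(I\setminus\cF,\cF)\ge K^{-C_0}$ and $I\cap\cF$ is a union of disjoint, non-adjacent arms $I_M^\pm(y_l)$. Let $\mathcal P_k$ be the space of real polynomials in $h$ of degree at most $k$.

\begin{lemma}\label{step}
Given $p,k,C_0$, there is $C_1\ge C_0$ such that the following hold for large $M$ under \textup{(i)--(iii)}.
\begin{enumerate}
\item[(a)] There is a linear map $T$ from $\mathcal P_k^p$ to real potentials, with $\|T\|\le K^{C_1}$, such that adding $Ta$ to $V$ adds $a_i$ to $j^k\Phi_M^{y_i}$ and preserves \textup{(ii)}.
\item[(b)] There is $W$ with $\|W\|_\rho\le1/K$ such that, for the potentials $V_a=V+W+Ta$ with $|a|\le2e^{-M/2}$, every admissible arm has $\|G_I\|\le K^{C_1}$.
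\item[(c)] Choose admissible arms $I^-_{N_i'}(y_i)$ and $I^+_{N_i}(y_i)$ at each center. Let $J_i(a)\in\mathcal P_k$ be continuous on $|a|\le2e^{-M/2}$, with $|J_i(a)-j^k\Phi_M^{y_i}[V]|\le e^{-M/2}$. Then some such $a$ satisfies $j^k\Phi^{y_i}_{N_i',N_i}[V_a]=J_i(a)$ for all $i$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $x$ belong to $\cF$ or to an admissible arm. Multiplying $p$ polynomials from Lemma \ref{interp}, we get $P_x$ with $P_x(x)=1$, $P_x=0$ on $\cF\setminus\{x\}$, and $\|P_x\|_\rho\le K^C$.

(a) Put $Ta=\sum_iP_{y_i}^{k+1}U_i$. Here $U_i$ is the polynomial of degree at most $k$ in the local coordinates $\sin2\pi(x-y_i)_l$, $1\le l\le d$, that has the same $k$-jet at $y_i$ as $a_i(x-y_i)/P_{y_i}(x)^{k+1}$. Then $\|T\|\le K^C$. The $k$-jet of $Ta$ is $a_i$ at $y_i$, and is zero at all points of $\cF$ that are not centers. This proves (a).

(b) The admissible arms contain at most $2pK^{C_0}$ points outside $\cF$. Sum $P_x^{2k+2}$ over these points and divide by a suitable power of $K$. The result $W_0$ has zero $k$-jet on $\cF$, has norm at most $1/K$, and is at least $K^{-C}$ at each of these points.

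Consider the potential $V+uW_0$, $0\le u\le1$, and an admissible arm $I$. The block on $I\cap\cF$ does not depend on $u$, and its inverse has norm at most $e^{2M^b}$. The Schur complement on $I\setminus\cF$ is a fixed symmetric matrix plus $uW_0$, so its eigenvalues increase in $u$ at rate at least $K^{-C}$. Hence the set of $u$ for which one of them lies in $[-\eta,\eta]$ has measure at most $2\eta K^{C+C_0}$. There are at most $2pK^{C_0}$ arms. So, with $\eta=K^{-C'}$ and $C'$ large, some $u$ avoids all these sets. Take $W=uW_0$. Block inversion bounds $\|G_I\|$ by a power of $K$. By (P) such a bound survives the addition of $Ta$, whose norm is at most $2K^Ce^{-M/2}$.

(c) We have $j^k\Phi_M^{y_i}[V_a]=j^k\Phi_M^{y_i}[V]+a_i$. By \eqref{res}, Lemma \ref{decay}, (b) and (P), this differs from $j^k\Phi^{y_i}_{N_i',N_i}[V_a]$ by at most $K^Ce^{-2M}\le e^{-M/2}$. So the continuous map
\[
a\longmapsto\big(a_i+J_i(a)-j^k\Phi^{y_i}_{N_i',N_i}[V_a]\big)_{i\le p}
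\]
sends the ball $|a|\le2e^{-M/2}$ into itself. Apply Brouwer's fixed point theorem.
\end{proof}

\begin{lemma}\label{complete}
Given $p,k,C_0$, let $M$ be large. Assume \textup{(i)} and \textup{(ii)}, and that the centers are separated with constant $K^{-C_0}$. Let $J_i\in\mathcal P_k$ satisfy $|J_i-j^k\Phi_M^{y_i}|\le e^{-M/2}$. Then there is $V'$ with $\|V'-V\|_\rho<3/K$ for which every $y_i$ is regular and $j^k\Phi^{y_i}=J_i$.
\end{lemma}

\begin{proof}
Let $M_0=M$, $M_{s+1}=M_s^{\lceil1/b\rceil}$, $K_s=e^{M_s^\theta}$ and $V^0=V$. At scale $M_s$, and with the constant $C_0+1$, condition (iii) holds and all arms with $M_s\le N\le M_{s+2}$ are admissible. Lemma \ref{step} turns $V^s$ into $V^{s+1}$ with $\|V^{s+1}-V^s\|_\rho\le2/K_s$, with $j^k\Phi^{y_i}_{M_{s+1}}=J_i$, and with
\[
\|G_{I_N^\pm(y_i)}\|\le K_s^{C_1}\le\tfrac12e^{N^b}\qquad(M_{s+1}\le N\le M_{s+2}).
\]
So the hypotheses hold again at the next scale. Let $V'=\lim V^s$. Then $\|V'-V^{s+1}\|_\rho\le3/K_{s+1}$, which is smaller than any fixed power of $1/K_s$. By (P), the centers are regular for $V'$. By the resolvent identity and Cauchy's estimates, $|j^k\Phi^{y_i}_{M_{s+1}}[V']-J_i|\le K_s^C/K_{s+1}\to0$.
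\end{proof}

\subsection{Creating a resonance}
A \emph{configuration} is a potential $V\in\cV$ together with finitely many separated regular centers $y$, each with $\Phi^y(0)=0$. We write $\ell_y$ for the linear part of $\Phi^y$.

\begin{lemma}\label{moves}
Fix $0<\varepsilon\le\varepsilon_0$, $k\ge1$, a configuration, and one of its centers $y$. Each of the following can be achieved by an arbitrarily small change of $V$. The result is a configuration, and the $k$-jets at the remaining old centers are preserved, except at $y$ in \textup{(1)} and at $z$ in \textup{(3)}.
\begin{enumerate}
\item \emph{Tilting.} Given a linear form $\xi$, add $\delta\xi$ to $\ell_y$, for some $\delta>0$.
\item \emph{Copying.} If $\ell_y\ne0$, add a new center whose linear part is as close to $\ell_y$ as we wish.
\item \emph{Merging $y$ into $z$.} Let $\ell_y\neq0$, let $z$ be another center, and let $1\le q\le k$. Let $\mu\ne0$ be real, with $\mu>0$ if $q$ is odd. Delete the center $y$ and add $\mu\ell_y^{\,q}$ to $j^q\Phi^z$.
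\end{enumerate}
\end{lemma}

\begin{proof}
Write $J_w=j^k\Phi^w$ for each center $w$, and let $M\to\infty$. Constants may depend on all the data except $M$. By \eqref{limit}, the hypotheses of Lemma \ref{complete} hold with these $J_w$. They still hold if $J_y$ is replaced by $J_y+e^{-M}\xi$, which proves (1).

(2) We have $|\Phi_M^y(0)|\le e^{-M}$. Since $\theta>b$, Cauchy's estimates show that the differential of $\Phi^y_M$ is $\ell_y+o(1)$ on $|h|\le2/K$. As $d\ge2$, the implicit function theorem gives a real curve in this ball, of diameter at least $1/K$, on which $\Phi_M^y=0$. The balls of radius $K^{-2}(1+|j|)^{-\sigma}$ about the points $w+j\omega$, with $w$ a center and $j\in\Z$, have total diameter $O(K^{-2})$. So for some $h$ on the curve, $y'=y+h$ avoids all of them. The enlarged set of centers is separated with constant $K^{-2}$, and (ii) holds at $y'$ by (P). Apply Lemma \ref{complete} with $J_{y'}=j^k\Phi_M^{y'}$.

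(3) \emph{Moving $y$ onto the orbit of $z$.} Let $C_2=C_1+2$, where $C_1$ is given by Lemma \ref{step} for $C_0=1$. By \eqref{cover} there is an integer $n$ with $K\le n\le K^C$ such that $y'=z+n\omega$ is within $K^{-C_2}$ of $y$. Replace the center $y$ by $y'$, and put $J_{y'}=J_y$. Conditions (i)--(iii) hold with $C_0=1$, and $|j^k\Phi_M^w-J_w|\le K^{1-C_2}$ at every center, by \eqref{limit} and (P). By Lemma \ref{step}(a), after changing $V$ by at most $1/K$ we have $j^k\Phi_M^w=J_w$ at every center, and (i)--(iii) still hold.

Put $N=n^{\lceil2/b\rceil}$. Consider the arms
\[
I_N^-(z),\qquad I:=I^+_{n-1}(z)=I^-_{n-1}(y'),\qquad I^+_{N-n}(y'),
\]
and the arms $I_N^\pm(w)$ at the other centers. All their points, and all points of $\cF$, have the form $w+j\omega$ with $w\ne y$ an original center and $|j|\le N$. Distinct such points are at least $cN^{-\sigma}$ apart. Also $I\cap\cF=I_M^+(z)\cup I_M^-(y')$. So these arms are admissible for some $C_0$ independent of $M$. Let $V_a$ be the family given by Lemma \ref{step}(b) for this $C_0$, and write
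\[
t=t_I,\qquad\varphi=\Phi^z_{N,n-1},\qquad\widetilde\varphi=\Phi^{y'}_{n-1,N-n}.
\]
Eliminating the three displayed arms leaves the matrix $\left(\begin{smallmatrix}\varphi&\pm t\\\pm t&\widetilde\varphi\end{smallmatrix}\right)$ on $\{z,y'\}$. Hence, where $\widetilde\varphi\ne0$,
\begin{equation}\label{two}
\Phi_N^z=\varphi-t^2/\widetilde\varphi .
\end{equation}

\emph{Tuning the resonance.} We have $\|G_I\|\le K^C\le n^C$. Lemma \ref{decay} and the bound $|\det H_I|\le C^n$ give $e^{-Cn}\le|t(0)|\le e^{1-n}$. Define a real number $\beta=\beta(a)$ by $\beta^{q+1}=t(0)^2/\mu$, taking $\beta>0$ if $q$ is odd. This is possible by the assumption on $\mu$, and $\beta$ is continuous in $a$. Since $J_y(0)=0$,
\[
j^q\frac{t^2}{\beta-J_y}=\mu\,j^q\Big(\frac{t^2}{t(0)^2}\sum_{i=0}^q\beta^{q-i}J_y^{\,i}\Big)=:\mu\ell_y^{\,q}+e(a).
\]
The term $i=q$ contributes exactly $\mu\ell_y^{\,q}$. By (P), the $q$-jet of $t^2/t(0)^2$ is at most $n^C$. Therefore $|e(a)|+|\beta|\le n^C|\beta|\le e^{-M}$. By Lemma \ref{step}(c) we can choose $a$ so that
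\[
j^k\varphi=J_z-e(a),\qquad j^k\widetilde\varphi=J_y-\beta(a),\qquad j^k\Phi_N^w=J_w\quad(w\ne z,y').
\]
By \eqref{two}, $j^q\Phi_N^z=j^qJ_z+\mu\ell_y^{\,q}$.

\emph{Passing to infinite volume.} The Schur complement of $H_{I_N^+(z)}(0)$ at the site $y'$ is $\widetilde\varphi(0)=-\beta$. Thus $\|G_{I_N^+(z)}\|\le n^C/|\beta|\le e^{Cn}\le e^{N^b}$. The arms $I_N^-(z)$ and $I_N^\pm(w)$, $w\neq z,y'$, obey the same final bound. Discard the center $y'$, and apply Lemma \ref{complete} at scale $N$, prescribing at each remaining center its current jet $j^k\Phi_N^w$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{nonholder}]
Take $k=1$, the centers $z_0,\dots,z_{2d}$, the potential $V_*$, and $J_i=j^1V_*(z_i+\cdot)$. By \eqref{start}, the hypotheses of Lemma \ref{complete} hold strictly for $\varepsilon=0$ and a fixed large $M$. They therefore hold for some $0<\varepsilon\le\varepsilon_0$, which we now fix. We obtain a configuration with potential $V_0$ and with linear parts $\pm h_1,\dots,\pm h_d$ at $z_1,\dots,z_{2d}$.

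Suppose that $V_{k-1}$ gives such a configuration and that $j^{k-1}\Phi^{z_0}=0$. We find an arbitrarily close $V_k$ with the same properties and with $j^k\Phi^{z_0}=0$. The $k$th powers of linear forms span the homogeneous polynomials of degree $k$. So
\[
j^k\Phi^{z_0}=-\sum_r\mu_r\xi_r^k
\]
for finitely many $\mu_r\neq0$ and linear forms $\xi_r\ne0$. If $k$ is odd, we change the signs of the $\xi_r$ to make all $\mu_r>0$. For each $r$ in turn, use Lemma \ref{moves} as follows.
\begin{enumerate}
\item Make one copy of each of $z_1,\dots,z_{2d}$, and a further copy $w$ of $z_1$. If the copies are accurate enough, every linear form is a nonnegative combination of the linear parts of the first $2d$ copies. In particular $-\ell_w$ is such a combination.
\item Merge the copies with positive coefficient into $w$, with $q=1$, and discard the others. Now $\ell_w=0$.
\item Tilt $w$ so that $\ell_w=\delta\xi_r$.
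\item Merge $w$ into $z_0$, with $q=k$ and $\mu=\mu_r\delta^{-k}$.
\end{enumerate}
These steps add $\mu_r\xi_r^k$ to $j^k\Phi^{z_0}$ and preserve the $k$-jets at $z_1,\dots,z_{2d}$. After the last $r$ we have $V_k$.

Once $V_k$ is chosen, Lemma \ref{flat} gives $\eta_k<1/k$ with $\nu_{V_k}([-\eta_k,\eta_k])\ge\eta_k^{2d/k}$. Make all later changes so small that the limit $V$ lies in $\cV$ and $\|V-V_k\|_\rho<\eta_k$ for every $k\ge1$. By the min--max principle,
\[
\nu_V([-2\eta_k,2\eta_k])\ge\eta_k^{2d/k}.
\]
Thus $v=V/\varepsilon$ has positive Lyapunov exponent at all energies and satisfies the assertion about $\nu$.

Finally, suppose that $|L(E)-L(0)|\le C|E|^a$ for small real $E$, where we may take $a<1$. Since $L$ grows logarithmically, this then holds for all real $E$. By the Thouless formula, $L(i\eta)$ is the Poisson integral of $L|_\R$. Hence $L(i\eta)-L(0)\le C\eta^a$. By \eqref{thouless}, this contradicts the assertion about $\nu$.
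\end{proof}

\end{document}
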